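\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{coro}[defn]{Corollary}
\newtheorem{rk}[defn]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\A}{A}
\DeclareMathOperator{\Real}{Re}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Asymptotic cones of expanding gradient Ricci solitons without curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the blow-downs of every complete expanding gradient Ricci soliton $(M^n,g,\nabla f)$, weighted by the heat kernel, converge to a unique metric cone. If $f$ is proper and the scalar curvature satisfies $R\leq f/(\log f)^{2+\eps}$ at infinity, the convergence holds in the pointed Gromov--Hausdorff sense. The exponent $2$ is optimal in every dimension $n\geq 4$.
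\end{abstract}

\section{Introduction}

This paper is about the large scale shape of expanding Ricci solitons. We use two notions of limit. All manifolds are connected, and $d$ denotes the Riemannian distance.

\begin{defn}
Let $(M^n,g)$ be complete and let $p\in M$. An \textbf{asymptotic cone} is a pointed Gromov--Hausdorff limit of $(M,t_i^{-2}g,p)$ along some sequence $t_i\to+\infty$.

Let $\nu_t$ be probability measures on $M$. We say that $(M,t^{-2}g,p,\nu_t)$ converges \textbf{Gromov-weakly} to a pointed complete separable metric probability space $(X,d_X,o,\nu)$ if, for every $N$, the matrix of mutual distances between the base point and $N$ independent random points converges in law.
\end{defn}

A Gromov-weak limit of full support is unique up to isomorphism: see \cite{GPW}. The \textbf{metric cone} $C(\Sigma)$ over a space $(\Sigma,d_\Sigma)$, where $d_\Sigma$ may be infinite, has squared distance $r^2+r'^2-2rr'\cos\min(d_\Sigma,\pi)$. In general, asymptotic cones need not exist, be unique, or be metric cones. If $\Ric\geq0$ and the volume growth is Euclidean, they exist and are metric cones \cite{CC}, but uniqueness can still fail \cite{Per}.

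An \textbf{expanding gradient Ricci soliton} (EGS) is a triple $(M^n,g,\nabla f)$, $n\geq2$, with
\begin{equation}\label{sol}
\Ric+\frac g2=\Hess f .
\end{equation}
We call it complete if $g$ is complete, and we always normalize $f$ by $|\nabla f|^2+R=f$. In particular, $R\leq f$ on every EGS.

Chen and Deruelle \cite{CD} considered complete EGS with finite asymptotic curvature ratio $\A(g)=\limsup_{x\to\infty}d(p,x)^2|\Rm|(x)$. They proved that every blow-down sequence subconverges to a metric cone with a compact link of class $C^{1,\alpha}$. Under such quadratic decay the cone is now known to be unique, and it is smooth if the derivatives of the curvature decay as well: see \cite{CD}, \cite{Sie}, \cite{Der}. Cao and Liu \cite{CL} showed that in dimension $4$ it is enough to assume $\Ric\geq0$ and quadratic decay of $R$; see \cite{CLX} for higher dimensions. For nonnegative curvature operator, see \cite{SS}. Chan and Lee \cite{ChL} found positively curved examples whose curvature does not decay at all. To our knowledge, all earlier results on asymptotic cones of general EGS assume either a sign or a decay condition on the Ricci or the full curvature tensor.

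We remove these assumptions. Let
\[
L=\Delta+\langle\nabla f,\nabla\,\cdot\,\rangle ,
\]
and let $\nu_{x,s}$ be the heat kernel measure of $L$ with base point $x$ and time $s$. It is a probability measure (lemma \ref{diff}). The metric $t^{-2}g$ is isometric to a time slice of the associated Ricci flow, and $\nu_{p,2\log t}$ is then the conjugate heat kernel measure on that slice. Our main result is the following.

\begin{theo}[Cone structure at infinity]\label{main}
Let $(M^n,g,\nabla f)$ be any complete EGS. There is a metric cone $(X,d_X,o)=C(\Sigma)$, determined by the soliton, which is a complete separable length space and has the following properties.

1) For every $p\in M$ there is a probability measure $\nu_p$ on $X$, of full support, such that
\[
(M,t^{-2}g,p,\nu_{p,2\log t})\longrightarrow(X,d_X,o,\nu_p)\qquad\text{Gromov-weakly as }t\to+\infty .
\]
The cone $X$ is a point if and only if $f$ is constant.

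2) Assume that $M$ is noncompact, that $f$ is proper, and that
\begin{equation}\label{dini}
R\leq f\,\omega(f)\ \text{ outside a compact set},\qquad\int_1^{\infty}\frac{\sqrt{\omega(a)}}{a}\,da<\infty ,
\end{equation}
for some nonincreasing $\omega:[1,\infty)\to(0,\infty)$. Then $\Sigma$ is a finite disjoint union of compact length spaces, and for every $p\in M$,
\[
(M,t^{-2}g,p)\longrightarrow(X,d_X,o)\qquad\text{as }t\to+\infty
\]
in the pointed Gromov--Hausdorff sense. Moreover, the levels $f^{-1}(t^2/4)$, with the restriction of the distance $d/t$, converge to the unit sphere of $X$.
\end{theo}

Condition \eqref{dini} holds if $R$ is bounded above, and even if $R\leq f/(\log f)^{2+\eps}$ at infinity. We also show that $f$ is proper when $R$ is small at infinity. This gives a direct extension of the convergence statement of \cite{CD}, with $\A(g)<\infty$ replaced by decay of the scalar curvature alone, at no prescribed rate.

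\begin{coro}[Decaying scalar curvature]\label{cor}
Let $(M^n,g,\nabla f)$ be a complete noncompact EGS with $R\to0$ at infinity. Then $(M,g)$ has an asymptotic cone, this cone is unique, and it is a metric cone with compact link. It is enough to assume $\limsup_{x\to\infty}|R|<\delta_n$, for a dimensional constant $\delta_n>0$.
\end{coro}

One would like part 2) to hold whenever $f$ is proper. Our second theorem shows that this is false, and that \eqref{dini} is the exact threshold among regular moduli $\omega$.

\begin{theo}[Sharpness]\label{sharp}
Let $n\geq4$. Let $\omega:[1,\infty)\to(0,\infty)$ be nonincreasing, with $s\mapsto\log\omega(e^s)$ convex and $\int_1^\infty\sqrt{\omega(a)}\,da/a=\infty$. Then $\mathbb{R}^n$ carries a complete EGS such that $f$ is proper, $R\leq f\omega(f)$ outside a compact set, and there is no asymptotic cone along any sequence. In particular, this happens with $R\leq f/(\log f)^2$ at infinity.
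\end{theo}

\begin{rk}
Properness cannot simply be dropped from 2). Hyperbolic space, suitably scaled, is an EGS with constant $f$ and constant $R$, and it has no asymptotic cone. Nor can the regularity statements of \cite{CD} be extended to our setting. Indeed, a product of asymptotically conical solitons has in general a singular link, and $X=\mathbb{R}^k$ for the product of the Gaussian soliton $\mathbb{R}^k$ with a closed Einstein manifold.
\end{rk}

\begin{rk}
We do not know whether \eqref{dini} is sharp for $n=3$. We also do not know whether, for proper $f$ and without \eqref{dini}, an asymptotic cone must equal $X$ when it exists.
\end{rk}

The proof of theorem \ref{main} rests on one observation. On the Gaussian soliton, the function $4f(x)+4f(y)-d(x,y)^2$ is twice the scalar product, so it is an eigenfunction of $L$ with eigenvalue $1/2$ in each variable separately. On an arbitrary EGS, it is a subsolution of the same equation up to a logarithmic error. Heat flow in the two variables then produces a scalar product at infinity.

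Several ideas come from earlier work. The comparison argument is a variant of the weighted Laplacian comparison of \cite{WW}. The construction of a limit time slice from concentrating heat kernel measures follows the philosophy of Bamler's metric flows \cite{Bam}. For shrinking solitons with bounded scalar curvature and locally compact time-zero slice, Li and Zhang \cite{LZ} derived the cone formula from a one-sided radial inequality, symmetry and homogeneity. That mechanism also appears here, although our inequality is obtained differently. The examples are limits of solitons of Conlon and Deruelle \cite{CoD}, and their geometry is suggested by Topping's contracting cusps \cite{Top}.

\medskip
\textbf{Organization}. Section 2 compares the distance with the potential function along the heat flow. Section 3 contains the proof of theorem \ref{main}. In section 4 we prove the properness criterion and corollary \ref{cor}. Section 5 is devoted to theorem \ref{sharp}; it uses only lemma \ref{id} from the earlier sections.

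\section{Distance, potential function and heat kernel}

Let $(M^n,g,\nabla f)$ be a complete EGS and fix $p\in M$. In sections 2 and 3, the constants $C$ may depend on the soliton and on $p$. We set
\[
h=f+\frac n2,\qquad S=R+\frac n2,\qquad m(x)=\log(e+d(p,x)),\qquad m(x,y)=m(x)+m(y).
\]

\begin{lemma}\label{id}
We have $S\geq0$ and
\[
\Delta h=S,\qquad|\nabla h|^2=h-S,\qquad Lh=h,\qquad LR=-R-2|\Ric|^2 .
\]
In particular, $h\geq0$ and the function $\rho:=2\sqrt h$ is $1$-Lipschitz. For smooth $u$,
\begin{equation}\label{boch}
L|\nabla u|^2=2|\Hess u|^2+2\langle\nabla Lu,\nabla u\rangle-|\nabla u|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The bound $R\geq-n/2$ holds on every complete EGS \cite{Zha}, \cite{PRS}. The rest consists of the standard soliton identities and Bochner's formula.
\end{proof}

We introduce the function
\begin{equation}\label{theta}
\begin{split}
\Theta(x,y)&=\rho(x)^2+\rho(y)^2-d(x,y)^2\\
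&=2\rho(x)\rho(y)-\big[d(x,y)^2-(\rho(x)-\rho(y))^2\big].
\end{split}
\end{equation}
The bracket is nonnegative because $\rho$ is $1$-Lipschitz.

\begin{lemma}[Laplacian comparison]\label{comp}
If $x\neq y$ is not in the cut locus of $y$, then
\[
L_x\Theta(x,y)\geq\tfrac12\Theta(x,y)-Cm(x,y).
\]
\end{lemma}

\begin{proof}
Write $d=d(x,y)$. Let $\gamma:[0,d]\to M$ be the minimizing geodesic from $y$ to $x$, and let $H=h\circ\gamma$. If $\phi$ is Lipschitz with $\phi(0)=0$ and $\phi(d)=1$, the second variation formula gives
\[
\Delta_xd\leq\int_0^d\big((n-1)\phi'^2-\phi^2\Ric(\gamma',\gamma')\big).
\]
By \eqref{sol}, $\Ric(\gamma',\gamma')=H''-\frac12$. We integrate by parts and use $H'(d)=\langle\nabla h,\nabla_xd\rangle$ to get
\[
L_xd\leq\int_0^d\Big((n-1)\phi'^2+\tfrac12\phi^2+(\phi^2)'H'\Big).
\]
Put $\eps=\min\{d,(1+h(y))^{-1/2}\}$. Choose $\phi(u)^2=u^2/(\eps d)$ on $[0,\eps]$ and $\phi(u)^2=u/d$ on $[\eps,d]$. Then
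\[
d\int_0^d\phi'^2=1+\frac14\log\frac d\eps,\qquad d\int_0^d\frac{\phi^2}2\leq\frac{d^2}4,
\]
\[
d\int_0^d(\phi^2)'H'=h(x)-h(y)+\int_0^\eps\Big(\frac{2u}\eps-1\Big)H'(u)\,du .
\]
On $[0,\eps]$ we have $|H'|\leq\sqrt H\leq\sqrt{h(y)}+\eps/2$, so the last integral is at most $1$. Also $\log(d/\eps)\leq Cm(x,y)$, since $\rho(y)\leq\rho(p)+d(p,y)$. Therefore
\begin{equation}\label{ld2}
L_xd^2=2+2d\,L_xd\leq\tfrac12d^2+2h(x)-2h(y)+Cm(x,y).
\end{equation}
As $L\rho^2=4h$, this is the desired inequality.
\end{proof}

Let $(Z_s)_{s\geq0}$ be the diffusion generated by $L$. When it starts at $x$, the law of $Z_s$ is $\nu_{x,s}$, which has a smooth positive density for $s>0$. We write $P_su(x)=\int u\,d\nu_{x,s}$. We use It\^o's formula for the radial process \cite{Ken}, \cite{Cra}: $d(Z_s,y)^2$ satisfies the usual It\^o formula, with $L$ evaluated off the cut locus of $y$, up to an additional nonincreasing term.

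\begin{lemma}\label{diff}
The diffusion does not explode, and $\nu_{x,s}$ has moments of all orders, locally uniformly in $(x,s)$. Moreover,
\begin{gather}
P_sm\leq C(m+s),\qquad P_s\rho^2=e^s\rho^2,\qquad P_s\rho\leq e^{s/2}\rho,\label{mom}\\
e^{-s/2}P_s\big[\Theta(\cdot,y)\big](x)\geq\Theta(x,y)-Cm(x,y).\label{onevar}
\end{gather}
\end{lemma}

\begin{proof}
Let $u=1+d(p,\cdot)^2$. By \eqref{ld2}, $Lu\leq Cu$ off the cut locus, and $|\nabla u|^2\leq4u$. Hence $Lu^j\leq C_ju^j$ for every integer $j\geq1$. Stopping at the exit times of large balls shows that there is no explosion and that $P_su^j\leq e^{C_js}u^j$. The local martingales below are therefore martingales.

Now \eqref{mom} follows from Jensen's inequality and $Lh=h$. By lemma \ref{comp} and It\^o's formula, the left side of \eqref{onevar} is at least
\[
\Theta(x,y)-C\int_0^se^{-\sigma/2}\big(P_\sigma m(x)+m(y)\big)\,d\sigma ,
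\]
and the integral is at most $Cm(x,y)$.
\end{proof}

For $s,\sigma\geq0$, define
\[
\Theta_{s,\sigma}(x,y)=e^{-(s+\sigma)/2}\iint\Theta\;d\nu_{x,s}\,d\nu_{y,\sigma}.
\]
In the next lemma it is essential that $s$ and $\sigma$ tend to infinity independently.

\begin{lemma}[Scalar product at infinity]\label{lim}
As $\min(s,\sigma)\to\infty$, $\Theta_{s,\sigma}$ converges locally uniformly to a continuous symmetric function $\Theta_\infty$. We have
\begin{equation}\label{bounds}
\Theta(x,y)-Cm(x,y)\leq\Theta_{s,\sigma}(x,y)\leq2\rho(x)\rho(y),
\end{equation}
the same bounds hold for $\Theta_\infty$, and
\begin{equation}\label{eigen}
P_s\big[\Theta_\infty(\cdot,y)\big]=e^{s/2}\Theta_\infty(\cdot,y).
\end{equation}
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{theta} and \eqref{mom}. For the lower bound, apply \eqref{onevar} in each variable in turn and use \eqref{mom} for the error term. Integrating the lower bound against $\nu_{x,s}\otimes\nu_{y,\sigma}$ gives, for $s'\geq s$ and $\sigma'\geq\sigma$,
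\begin{equation}\label{mono}
\Theta_{s',\sigma'}\geq\Theta_{s,\sigma}-Ce^{-(s+\sigma)/2}\big(m(x,y)+s+\sigma\big).
\end{equation}
Thus the lower limit of $\Theta_{s,\sigma}$ is at least its upper limit, and the limit $\Theta_\infty$ exists pointwise. Dominated convergence gives \eqref{eigen}.

In particular, $\Theta_\infty=e^{-1}(P_1\otimes P_1)\Theta_\infty$. Since $\Theta_\infty$ has polynomial growth, it is continuous. Finally, \eqref{mono} says that the convergence is monotone up to an error which tends to $0$ locally uniformly. Dini's argument then shows that the convergence is locally uniform.
\end{proof}

\section{Proof of the main theorem \ref{main}}

\subsection{Construction of the cone}

Let $\widehat M=M\times(0,\infty)$. We regard $a=(x,\lambda)$ as the point $x$ in the manifold $(M,\lambda^2g)$, and we set
\[
|a|=\lambda\rho(x),\qquad\alpha a=(x,\alpha\lambda)\quad(\alpha>0).
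\]
For $a=(x,\lambda)$, $b=(y,\mu)$ and $0<\tau\leq\min(\lambda,\mu)$, put $s=2\log(\lambda/\tau)$ and $\sigma=2\log(\mu/\tau)$. Define $D_\tau(a,b)\geq0$ by
\begin{equation}\label{Dtau}
D_\tau(a,b)^2=\tau^2\iint d^2\;d\nu_{x,s}\,d\nu_{y,\sigma}=|a|^2+|b|^2-\lambda\mu\,\Theta_{s,\sigma}(x,y).
\end{equation}
The second equality uses \eqref{mom}. Note that
\[
D_\tau((x,\tau),(y,\tau))=\tau d(x,y),\qquad D_{\alpha\tau}(\alpha a,\alpha b)=\alpha D_\tau(a,b).
\]
By Minkowski's inequality, $D_\tau$ satisfies the triangle inequality. By lemma \ref{lim}, as $\tau\to0$, $D_\tau$ converges locally uniformly to the continuous function $D=D_0$ given by
\begin{equation}\label{D}
D(a,b)^2=|a|^2+|b|^2-\lambda\mu\,\Theta_\infty(x,y).
\end{equation}
So $D$ is symmetric and satisfies the triangle inequality, although it need not vanish on the diagonal. From \eqref{theta} and \eqref{bounds} we get, for $0\leq\tau\leq\min(\lambda,\mu)$,
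\begin{equation}\label{upper}
D_\tau(a,b)^2\leq(|a|-|b|)^2+\lambda\mu\big[d(x,y)^2-(\rho(x)-\rho(y))^2+Cm(x,y)\big].
\end{equation}
In particular,
\begin{equation}\label{same}
D((x,\lambda),(y,\lambda))^2\leq\lambda^2\big[d(x,y)^2+Cm(x,y)\big].
\end{equation}

Call a sequence $(a_i)$ in $\widehat M$ Cauchy if $D(a_i,a_j)\to0$ as $i,j\to\infty$. Identify two Cauchy sequences $(a_i)$, $(b_i)$ if $D(a_i,b_i)\to0$, and let $X$ be the set of classes. It does not depend on $p$. By passing to limits, $D$ extends to $\widehat M\sqcup X$ and still satisfies the triangle inequality. Its restriction $d_X$ to $X$ is a metric, which is complete by a diagonal argument.

For $\xi\in X$, the function $D(\cdot,\xi)$ is continuous on $\widehat M$ and has infimum $0$. Let $a$ range over a countable dense subset of $\widehat M$. Then the sets $\{\xi\in X:D(a,\xi)<\eps\}$ cover $X$ and have diameter at most $2\eps$. Hence $X$ is separable.

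By \eqref{D}, the sequence $(p,1/i)$ defines a point $o\in X$, and $D(a,o)=|a|$. We put $|\xi|=d_X(\xi,o)$. The dilations extend to $X$, and \eqref{D} passes to the limit in the form
\[
d_X(\alpha\xi,\beta\zeta)^2=\alpha^2|\xi|^2+\beta^2|\zeta|^2-\alpha\beta\big(|\xi|^2+|\zeta|^2-d_X(\xi,\zeta)^2\big).
\]
Let $\Sigma=\{|\xi|=1\}$. On $\Sigma$ we have $d_X\leq2$, so we can define $\angle\in[0,\pi]$ by $d_X=2\sin(\angle/2)$. Then
\[
d_X(\alpha\xi,\beta\zeta)^2=\alpha^2+\beta^2-2\alpha\beta\cos\angle(\xi,\zeta)\qquad(\xi,\zeta\in\Sigma).
\]

It remains to see that $\angle$ satisfies the triangle inequality. Suppose that $\vartheta=\angle(\xi,\xi')+\angle(\xi',\xi'')<\pi$. Drawing the two angles side by side in the plane, we find $\alpha>0$ with $d_X(\xi,\alpha\xi')+d_X(\alpha\xi',\xi'')=2\sin(\vartheta/2)$. Hence $\angle(\xi,\xi'')\leq\vartheta$. Thus $X$ is the metric cone over $(\Sigma,\angle)$.

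\subsection{Convergence in measure}

\textbf{Step 1: the limit of the diffusion.}
Let $a=(x,\lambda)$, start the diffusion at $x$, and set $a_s=(Z_s,\lambda e^{-s/2})$. By \eqref{mom}, \eqref{eigen} and \eqref{D},
\begin{equation}\label{mart}
\E\,D(a_s,b)^2=D(a,b)^2
\end{equation}
for all $b\in\widehat M$, and hence for all $b\in X$. The Markov property and \eqref{same} give, for $s\leq s'$,
\[
\E\,D(a_s,a_{s'})^2=\E\,D(a_s,a_s)^2\leq C\lambda^2e^{-s}(m(x)+s).
\]
So $(a_i)_{i\in\mathbb{N}}$ is almost surely a Cauchy sequence. It defines a random point $a_\infty\in X$, and by Fatou's lemma
\begin{equation}\label{fatou}
\E\,D(a_s,a_\infty)^2\leq C\lambda^2e^{-s}(m(x)+s),\qquad\E\,D(a_\infty,b)^2\leq D(a,b)^2 .
\end{equation}
We record two consequences.
\begin{itemize}
\item[(i)] Every $(x,\lambda)$ is at $D$-distance at most $C\lambda\sqrt{m(x)}$ from some point of $X$. This is \eqref{fatou} with $s=0$.
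\item[(ii)] If $\zeta\in X$ and $\eps>0$, then for every small enough $\mu$ there is $y\in M$ with $D((y,\mu),\zeta)<\eps$. This is \eqref{mart} for an $a$ with $D(a,\zeta)<\eps$.
\end{itemize}

From now on take $a=(p,1)$, and let $\nu_p$ be the law of $a_\infty$. Let $\zeta\in X$ and $\eps>0$. By (ii), for some integer $i\geq1$ the open set $\{y:D((y,e^{-i/2}),\zeta)<\eps\}$ is nonempty. So it contains $Z_i$ with positive probability. On this event, the conditional expectation of $d_X(a_\infty,\zeta)^2$ given $Z_i$ is less than $\eps^2$, by \eqref{fatou}. Hence $\nu_p$ has full support.

\medskip
\textbf{Step 2: convergence of distances.}
Let $Z'$ be an independent copy of $Z$, and define $a'_s$ accordingly. Then
\[
e^{-s}d(Z_s,Z'_s)^2-D(a_s,a'_s)^2=e^{-s}(\Theta_\infty-\Theta)(Z_s,Z'_s).
\]
The mean of the right side is $\Theta_\infty(p,p)-\Theta_{s,s}(p,p)$, which tends to $0$. By \eqref{bounds} and \eqref{mom}, the mean of its negative part is at most $Ce^{-s}(1+s)$. So it tends to $0$ in $L^1$. With \eqref{fatou} we obtain
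\begin{equation}\label{conv1}
e^{-s/2}d(Z_s,Z'_s)\longrightarrow d_X(a_\infty,a'_\infty)\qquad\text{in }L^2 .
\end{equation}

Next, $\Theta(\cdot,p)\leq2\rho(p)\rho$. Together with \eqref{mom} and \eqref{onevar}, this gives $\E|\Theta(Z_s,p)|\leq Ce^{s/2}$. That is, $\E|d(p,Z_s)^2-\rho(Z_s)^2|\leq Ce^{s/2}$. Since $\big||a_s|-|a_\infty|\big|\leq D(a_s,a_\infty)$, we get
\begin{equation}\label{conv2}
e^{-s/2}d(p,Z_s)\longrightarrow|a_\infty|\qquad\text{in }L^2 .
\end{equation}

Apply \eqref{conv1} and \eqref{conv2} to $N$ independent diffusions, with $s=2\log t$. This proves the Gromov-weak convergence. We also get $\int|\xi|^2d\nu_p=4h(p)$ for every $p$. So $X$ is a point if and only if $h\equiv0$. Since $Lh=h$, this means exactly that $f$ is constant.

\medskip
\textbf{Step 3: $X$ is a length space.}
Let $\zeta,\zeta'\in X$ and $\eps>0$. Since $\nu_p$ has full support, \eqref{fatou}, \eqref{conv1} and \eqref{conv2} give the following for all small $\lambda$. There are $x,x'\in M$ such that $(x,\lambda)$ and $(x',\lambda)$ are $\eps$-close to $\zeta$ and $\zeta'$ respectively, and
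\[
\lambda d(x,x')\leq d_X(\zeta,\zeta')+\eps,\qquad\lambda d(p,x)\leq|\zeta|+\eps .
\]
Let $y$ be a midpoint of $x$ and $x'$. At these three points, $\lambda^2m\to0$ as $\lambda\to0$. By \eqref{same} and (i), some point of $X$ near $(y,\lambda)$ lies within $\frac12d_X(\zeta,\zeta')+2\eps$ of both $\zeta$ and $\zeta'$.

A complete space with approximate midpoints is a length space. A metric cone is a length space exactly when the metric of its link is intrinsic at distances less than $\pi$ \cite[Theorem 3.6.17]{BBI}. So $\angle=\min(d_\Sigma,\pi)$, where $d_\Sigma$ is the length metric induced by $\angle$. This ends the proof of part 1).

\subsection{Gromov--Hausdorff convergence}

We now assume that $f$ is proper and that \eqref{dini} holds. Put $\delta(r)=\omega(r^2/8)+2n/r^2$. This function is nonincreasing, and $\int^\infty\sqrt{\delta(r)}\,dr/r<\infty$. For $r_0$ large, on $\{\rho\geq r_0\}$ we have
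\[
1-|\nabla\rho|^2=S/h\leq\delta(\rho)\leq\tfrac12 .
\]
Let $\Gamma=\{\rho=r_0\}$, which is compact. The flow of $\nabla\rho/|\nabla\rho|^2$ gives a diffeomorphism $(x,r)\mapsto x_r$ from $\Gamma\times[r_0,\infty)$ onto $\{\rho\geq r_0\}$, with $\rho(x_r)=r$ and
\[
d(x_r,x_{r'})\leq(1+\delta(r))(r'-r)\qquad(r\leq r').
\]
In particular, $d(p,x_r)=r+o(r)$ uniformly in $x$, and $m(x_r)\leq C\log r$.

\medskip
\textbf{Step 1: the gradient lines converge in $X$.}
Set $b_r(x)=(x_r,1/r)$, so that $|b_r(x)|=1$. For $r\leq r'\leq2r$ and $0\leq\tau\leq1/r'$, inequality \eqref{upper} gives
\[
D_\tau(b_r(x),b_{r'}(x))^2\leq3\delta(r)+Cr^{-2}\log r .
\]
By \eqref{dini}, the square roots of these bounds are summable over dyadic scales. So there is a function $\mathcal{E}(r)$, tending to $0$ at infinity, such that
\begin{equation}\label{chain}
D_\tau(b_r(x),b_{r'}(x))\leq\mathcal{E}(r)\qquad\text{for all }x\in\Gamma,\ r'\geq r,\ 0\leq\tau\leq1/r'.
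\end{equation}
Taking $\tau=0$, we obtain a point $\xi(x)\in\Sigma$ with $D(b_r(x),\xi(x))\leq\mathcal{E}(r)$. Since $D$ is continuous on $\widehat M\times\widehat M$,
\[
\limsup_{y\to x}d_X(\xi(x),\xi(y))\leq D(b_r(x),b_r(x))+2\mathcal{E}(r)\leq3\mathcal{E}(r)
\]
for every $r$. Thus $\xi:\Gamma\to\Sigma$ is continuous.

Let $\zeta\in\Sigma$. By (ii), $\zeta$ is a limit of points $(y,\mu)$ with $\mu\to0$. Then $\mu\rho(y)\to1$. So $y=x_r$ with $r\to\infty$, and $(y,\mu)=\mu r\,b_r(x)$ with $\mu r\to1$. Hence $\zeta$ lies in the closure of the compact set $\xi(\Gamma)$. It follows that $\xi$ is onto and $\Sigma$ is compact. The classes of the relation $d_\Sigma<\infty$ are open. So there are finitely many of them, and each is a compact length space.

\medskip
\textbf{Step 2: uniform convergence of distances.}
Fix $\eps\in(0,1)$ and $r_1\geq r_0$. Let $x,y\in\Gamma$ and $\alpha,\beta\in[\eps,1/\eps]$, and let $t\geq r_1/\eps$. We have
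\[
t^{-1}d(x_{\alpha t},y_{\beta t})=D_{1/t}\big(\alpha b_{\alpha t}(x),\beta b_{\beta t}(y)\big).
\]
By scaling and \eqref{chain},
\[
D_{1/t}\big(\alpha b_{\alpha t}(x),\alpha b_{r_1}(x)\big)=\alpha D_{1/(\alpha t)}\big(b_{\alpha t}(x),b_{r_1}(x)\big)\leq\mathcal{E}(r_1)/\eps ,
\]
and likewise for $y$. So $t^{-1}d(x_{\alpha t},y_{\beta t})$ differs by at most $2\mathcal{E}(r_1)/\eps$ from $D_{1/t}(\alpha b_{r_1}(x),\beta b_{r_1}(y))$. The points $\alpha b_{r_1}(x)$ and $\beta b_{r_1}(y)$ range over a fixed compact subset of $\widehat M$. Hence, as $t\to\infty$, the last quantity converges uniformly to $D(\alpha b_{r_1}(x),\beta b_{r_1}(y))$. This in turn is within $2\mathcal{E}(r_1)/\eps$ of $d_X(\alpha\xi(x),\beta\xi(y))$. Letting $r_1\to\infty$, we conclude that
\[
t^{-1}d(x_{\alpha t},y_{\beta t})\longrightarrow d_X(\alpha\xi(x),\beta\xi(y))
\]
uniformly in $x,y\in\Gamma$ and $\alpha,\beta\in[\eps,1/\eps]$.

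Define $\Pi_t:M\to X$ by $\Pi_t(x_r)=(r/t)\,\xi(x)$, and by $\Pi_t=o$ on $\{\rho<r_0\}$. The set $\{\rho\leq\eps t\}$ lies in $B(p,\eps t+o(t))$, and $\Pi_t$ maps it into the closed ball of radius $\eps$ about $o$. Also, $\xi$ is onto. So the maps $\Pi_t$ are pointed Gromov--Hausdorff approximations from $(M,t^{-2}g,p)$ to $(X,d_X,o)$, with errors tending to $0$. Since $f^{-1}(t^2/4)=\{\rho^2=t^2+2n\}$, the statement on the levels follows as well. Theorem \ref{main} is proved.\hfill$\square$

\section{Properness of the potential function}

Corollary \ref{cor} follows from part 2) of theorem \ref{main}, with $\omega(a)=C/a$, and from the next proposition.

\begin{prop}
There is $\delta_n>0$ such that, if a complete EGS satisfies $|R|\leq\delta_n$ outside a compact set, then $f$ is proper.
\end{prop}

\begin{proof}
Let $|R|\leq\delta\leq1/4$ outside a nonempty compact set $K$. Outside $K$,
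\[
f-\delta\leq|\nabla f|^2\leq f+\delta,\qquad\Delta f\geq\frac n2-\delta .
\]

\textbf{Step 1.} We claim the following for $\delta$ small, depending only on $n$. If $d(x,K)>10$ and $f(x)<2\delta$, then the component of $\{f<2\delta\}$ through $x$ lies in $B(x,1)$.

Otherwise this component contains points $x_j$ with $d(x,x_j)=2j\sqrt\delta$, for $0\leq j\leq1/(2\sqrt\delta)$. The balls $B_j=B(x_j,\sqrt\delta)$ are disjoint. Since $|\nabla\sqrt{f+\delta}|\leq1/2$ outside $K$, we have $f+\delta\leq9\delta$ on each $B_j$, and $|f|$ and $|\nabla f|$ are bounded by a universal constant on $B(x,10)$.

We use the volume comparison theorem for a lower bound on $\Ric-\Hess f$ and a bound on $|\nabla f|$ \cite[Theorem 1.2(a)]{WW}. It gives
\[
\vol B_j\geq c_n\delta^{n/2}\vol B(x_j,9)\geq c_n\delta^{n/2}\vol B(x,8).
\]
Now move the $B_j$ by the flow of $\nabla f$ for the time $\log(1/\delta)$. At time $s$ we have $f+\delta\leq9\delta e^s$, so each trajectory has length at most $6$. The images are therefore disjoint subsets of $B(x,8)$. Their volumes have been multiplied by at least $\delta^{\delta-n/2}$. Summing over $j$ gives $\frac12c_n\delta^{\delta-1/2}\leq1$, which is false for small $\delta$.

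\medskip
\textbf{Step 2.} Suppose that $f$ is bounded along a sequence $x_i\to\infty$. On $\{f\geq3\delta/2\}\setminus K$ we have $|\nabla f|^2\geq\delta/2$. So, after following $-\nabla f$ for a bounded distance, we may assume that $f(x_i)<2\delta$. For large $i$, the component $\Omega$ of $\{f<2\delta\}$ through $x_i$ lies in $B(x_i,1)$. Its boundary is a union of components of the level $\{f=2\delta\}$, which is regular there.

Follow $\nabla f/|\nabla f|^2$ from $\partial\Omega$. These curves enter $\{f>\max_Kf\}$ after a length bounded independently of $i$. For large $i$ they therefore never meet $K$, and they exist for all positive times. Let $U$ be the union of $\Omega$ and these curves. It is open. It is also closed, because $U\cap\{f\leq c\}$ is compact for every $c\geq2\delta$. As $U$ is nonempty and misses $K$, this contradicts the connectedness of $M$.
\end{proof}

\section{Solitons without an asymptotic cone}

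We prove theorem \ref{sharp}. The example is a K\"ahler soliton on $\mathbb{C}^2$. It is obtained as a limit of asymptotically conical solitons, indexed by $\eps\in(0,1]$, whose links develop a cusp as $\eps\to0$. In this section the constants $c,C$ do not depend on $\eps$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to spatial infinity and may depend on $\eps$.

To a positive matrix $(g_{j\bar k})$ we associate the Riemannian metric $g=4\Real(g_{j\bar k}dz^jd\bar z^k)$, and we put $\psi=\log\det(g_{j\bar k})$. With this convention, for K\"ahler metrics,
\[
\Delta u=g^{j\bar k}u_{j\bar k},\qquad|\nabla u|^2=g^{j\bar k}u_ju_{\bar k},\qquad R=-\Delta\psi .
\]

\subsection{A family of K\"ahler cones}

We first regularize $\omega$. The function $\kappa_0(s)=-\frac12\log\omega(e^s)$ is concave and nondecreasing, and $I(s)=\int_0^se^{-\kappa_0}$ tends to infinity. The function $\kappa_1=\kappa_0+\log I$ is also concave and nondecreasing. It satisfies $e^{\kappa_1(s)}\geq s$ and $\int^\infty e^{-\kappa_1}=\infty$. The last property forces its slope to tend to $0$.

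Replace $\kappa_1$ by an affine function on a half-line $(-\infty,s_0]$, with $s_0$ large, and mollify. We get a smooth function $\kappa$ on $\mathbb{R}$ with
\begin{equation}\label{kappa}
\begin{gathered}
0\leq\kappa'\leq\tfrac14,\qquad-C\leq\kappa''\leq0,\qquad\int_0^\infty e^{-\kappa}=\infty,\qquad\int_0^\infty e^{-2\kappa}<\infty,\\
e^{-2\kappa(\log a)}=o(\omega(a))\quad\text{as }a\to\infty .
\end{gathered}
\end{equation}
For $0<\theta\leq2$, set $q(\theta)=\theta^{-2}e^{-2\kappa(-\log\theta)}$. Then
\[
-2\leq\frac{\theta q'}{q}\leq-\frac32,\qquad\theta^2|q''|\leq Cq,\qquad\theta^2q\leq C,\qquad\int_0^2\theta q\,d\theta<\infty .
\]
Define $w$ on $[0,1]$ by $w''(\theta)=q(\theta+\eps)$ and $w(1)=w'(1)=0$. Then $w'\leq0$ and
\begin{equation}\label{w}
0\leq w\leq C,\qquad\theta|w'|+\theta^2w''\leq C,\qquad\theta w''\leq C(1+|w'|).
\end{equation}
For the last inequality, note that $|w'(\theta)|\geq\theta q(2\theta+2\eps)\geq\theta w''(\theta)/4$ when $\theta\leq1/2$.

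We describe the cone in moment coordinates $\eta_1,\eta_2\geq0$, as in \cite{Gui}. Put
\[
F=\eta_1+\eta_2,\qquad\theta=\frac{\eta_1}{F},\qquad W=1+\theta(1-\theta)w'',\qquad N=\frac{\theta(1-\theta)}{W},
\]
and let $u=\sum_j(\eta_j\log\eta_j-\eta_j)+Fw(\theta)$. A computation gives
\[
(u_{jk})=\frac{dF^2}F+\frac{F\,d\theta^2}N,\qquad\det(u_{jk})=\frac W{\eta_1\eta_2}.
\]
The relations $\log|z^j|^2=\partial u/\partial\eta_j$ read
\[
|z^1|^2=\eta_1e^{w+(1-\theta)w'},\qquad|z^2|^2=\eta_2e^{w-\theta w'} .
\]
They define a homogeneous diffeomorphism of the closed quadrant minus the origin. So $F$ and $\theta$ are smooth functions on $\mathbb{C}^2\setminus\{0\}$, and $F(\lambda z)=|\lambda|^2F(z)$.

Let $(g_0)_{j\bar k}=F_{j\bar k}$. Since $F$ is the Legendre transform of $u$, we have $\eta_j=z^j\partial_jF$, and off the axes the matrix $(z^j\bar z^kF_{j\bar k})$ is the inverse of $(u_{jk})$. It follows that
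\[
\psi_0:=\log\det(F_{j\bar k})=-G(\theta),\qquad G=\log W+2w+(1-2\theta)w' .
\]
As $G$ is finite on $[0,1]$, $g_0$ is positive on the axes too. Hence $g_0$ is a smooth torus-invariant K\"ahler cone metric, with radial function $r=2\sqrt F$ and $\frac12r\partial_r=\Real(z^1\partial_1+z^2\partial_2)$. For this metric,
\[
|\nabla F|^2=F,\qquad\langle\nabla F,\nabla\theta\rangle=0,\qquad|\nabla\theta|^2=\frac NF,\qquad\Delta[\chi(\theta)]=\frac{(N\chi')'}F .
\]

\begin{lemma}\label{cones}
We have $F\leq C|z|^2$, $\;g_0^{1\bar1}+g_0^{2\bar2}\leq C$, and
\[
|\nabla(\eta_1+\eps F)|_{g_0}^2\leq\frac{CF}{q(\theta+\eps)},\qquad R_{g_0}+|\nabla\psi_0|_{g_0}^2\leq\frac{Cq(\theta+\eps)}F .
\]
\end{lemma}

\begin{proof}
By \eqref{w}, $|z^2|^2\geq\eta_2$ everywhere, and $|z^1|^2\geq c\eta_1$ where $\theta\geq1/2$. This gives the first bound. Next, $g_0^{1\bar1}+g_0^{2\bar2}=\sum_j|z^j|^2u_{jj}$ equals
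\[
e^{w-(1-\theta)|w'|}\big(1+\theta(1-\theta)^2w''\big)+e^{w+\theta|w'|}\big(1+\theta^2(1-\theta)w''\big),
\]
which is bounded by \eqref{w}. For the third bound, $|\nabla(\eta_1+\eps F)|^2=F((\theta+\eps)^2+N)$, and $N\leq1/w''$.

Finally, $G'=W'/W+(1-2\theta)w''$, so that $N'+NG'=1-2\theta$. Therefore
\[
F\big(R_{g_0}+|\nabla\psi_0|^2\big)=(NG')'+NG'^2=NG''+(1-2\theta)G' .
\]
The bounds on $q'$ and $q''$ give $|W'|+\theta|W''|+\theta|w'''|\leq Cw''$. As $W\geq1$, we get $|G'|\leq Cw''$ and $\theta G''\leq Cw''$. We conclude using $0\leq N\leq\theta$.
\end{proof}

\subsection{Uniform estimates for the solitons}

We apply \cite[Theorem A]{CoD} to the trivial resolution $\mathbb{C}^2$ of the cone. There is no exceptional set of positive dimension, so the positivity condition of that theorem is empty. In our normalization, it gives a unique complete K\"ahler EGS $g=g_\eps$ on $\mathbb{C}^2$ with $\nabla f=\frac12r\partial_r$ and
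\begin{equation}\label{asym}
|\nabla_{g_0}^i(g-g_0-2\Ric(g_0))|_{g_0}=O(r^{-4-i}),\qquad i\geq0 .
\end{equation}
By uniqueness, $g$ is torus-invariant. At the origin, $\nabla f=0$ and $\Delta f=2$, so $f(0)=R(0)=0$. Here $h=f+2$.

By \eqref{sol}, $\varphi=\psi+f$ satisfies $\varphi_{j\bar k}=g_{j\bar k}$. Put $y_j=z^j\partial_j\varphi$, with no summation. These functions are nonnegative, since $\varphi$ is radial and subharmonic in each variable. Moreover $\nabla y_j=\Real(z^j\partial_j)$, and hence $y_1+y_2=f$. Set
\[
v=y_1+1+\eps h,\qquad Q=R+|\nabla\psi|^2,\qquad T=g^{1\bar1}+g^{2\bar2}.
\]
Note that $1\leq v\leq2h$. The quantity $Q$ is familiar from Perelman's estimates for the K\"ahler--Ricci flow \cite{ST}.

By \eqref{asym}, $\frac12r\partial_ry_j=\langle\nabla f,\nabla y_j\rangle=\eta_j+O(1)$. So $y_j=\eta_j+O(\log r)$. Thus, uniformly at infinity, $h/F\to1$, $\varphi/F\to1$ and $v/h-(\theta+\eps)\to0$. Note also that $\nabla v$ is the same vector field as $\nabla^{g_0}(\eta_1+\eps F)$, and that $Q=R_{g_0}+|\nabla\psi_0|_{g_0}^2+O(r^{-4})$. Lemma \ref{cones} now gives
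\begin{equation}\label{atinf}
\limsup_{z\to\infty}T\leq C,\qquad\limsup_{z\to\infty}\frac{|\nabla v|^2q(v/h)}{h}\leq C,\qquad\limsup_{z\to\infty}\frac{hQ}{q(v/h)}\leq C .
\end{equation}

\begin{lemma}\label{subsol}
We have $LT\geq0$, $\;LQ\geq-Q$ and $Lv=v$. Where $\nabla v\neq0$, we have $L\log|\nabla v|^2\geq1$.
\end{lemma}

\begin{proof}
Each of the four real coordinates $x$ of $\mathbb{C}^2$ satisfies $Lx=x/2$, and $T=2\sum|\nabla x|^2$. So $LT\geq0$ by \eqref{boch}.

Next, $L\psi=-R+\langle\nabla f,\nabla\varphi\rangle-|\nabla f|^2=-R+f-|\nabla f|^2=0$. The Hermitian part of $\Hess\psi$ is $-\Ric$. By lemma \ref{id},
\[
LQ=-Q+2|\Hess\psi|^2-2|\Ric|^2\geq-Q .
\]

We have $\Delta y_1=g^{j\bar k}\partial_j(z^1g_{1\bar k})=1+z^1\partial_1\psi$ and $\langle\nabla f,\nabla y_1\rangle=z^1\partial_1f$. Hence $Ly_1=1+y_1$, and $Lv=v$. By \eqref{boch}, $L|\nabla v|^2=2|\Hess v|^2+|\nabla v|^2$. Since $\nabla v$ is real holomorphic, $\Hess v$ is Hermitian and its eigenvalues come in pairs. So $\big|\nabla|\nabla v|^2\big|^2\leq2|\Hess v|^2|\nabla v|^2$, which gives the last inequality.
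\end{proof}

\begin{lemma}[Compactness]\label{cpt}
We have $(g_{j\bar k})\geq c\,\mathrm{Id}$ and $f\geq c|z|^2$. On each compact set, all derivatives of $g$ and $f$ are bounded independently of $\eps$.
\end{lemma}

\begin{proof}
The maximum principle and \eqref{atinf} give $T\leq C$, which is the first bound. Then $\frac12r\partial_rf=|\nabla f|^2\geq c|z|^2$, which gives the second.

Choose $C_0$, independent of $\eps$, with $F\leq\frac12C_0|z|^2$. The function $\varphi-C_0|z|^2$ attains its maximum. At that point, $(g_{j\bar k})\leq C_0\mathrm{Id}$ and $f=y_1+y_2=C_0|z|^2$. So the maximum equals the value of $\psi$ there, which is at most $2\log C_0$. Hence $\psi\leq\varphi\leq C_0|z|^2+2\log C_0$ everywhere. Together with the lower bound, this shows that $g$ is uniformly equivalent to the Euclidean metric on each compact set.

The same is then true, for $t\in[\frac12,1]$, of the K\"ahler--Ricci flow obtained by pulling back $tg$ by $z\mapsto z/\sqrt t$. By \cite{SW}, a K\"ahler--Ricci flow which is uniformly equivalent to a fixed metric on a parabolic cylinder satisfies interior estimates of all orders. This bounds the derivatives of $g$. Those of $f$ follow from $df=g(\frac12r\partial_r,\cdot)$ and $f(0)=0$.
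\end{proof}

In the next two lemmas, $\ell=\log(h/v)\geq-\log2$.

\begin{lemma}[Gradient estimate]\label{grad}
We have $|\nabla v|^2/v^2\leq Ce^{2\kappa(\ell)}/h$.
\end{lemma}

\begin{proof}
Let $\Phi=C_1h/q(v/h)=C_1v^2h^{-1}e^{2\kappa(\ell)}$. Choose $C_1$, independent of $\eps$, so that $C_1e^{2\kappa(-\log2)}\geq1$ and $\limsup_{z\to\infty}|\nabla v|^2/\Phi<1$. This is possible by \eqref{atinf}.

Put $a=|\nabla v|^2/v^2$ and $b=|\nabla h|^2/h^2\leq1/h$. Then $L\log v=1-a$, $L\log h=1-b$ and $L\ell=a-b$. By \eqref{kappa},
\[
L\log\Phi=1-2a+b+2\kappa'(\ell)(a-b)+2\kappa''(\ell)|\nabla\ell|^2\leq1-\tfrac32a+b .
\]
Where $|\nabla v|^2\geq\Phi$, we have $a\geq1/h\geq b$, and so $L\log(|\nabla v|^2/\Phi)>0$ by lemma \ref{subsol}. By the maximum principle, $|\nabla v|^2<\Phi$ everywhere.
\end{proof}

\begin{lemma}[Scalar curvature estimate]\label{scal}
We have $R\leq Ch\,e^{-2\kappa(\log h)}$.
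\end{lemma}

\begin{proof}
Let $\beta=v-\frac12\in[v/2,v]$, so that $L\beta=\beta+\frac12$. Consider
\[
B=\frac{q(\beta/h)}h=\frac h{\beta^2}\,e^{-2\kappa(\log(h/\beta))}.
\]
As a function of $(h,\beta)$, it is homogeneous of degree $-1$. By \eqref{kappa},
\[
B_\beta\leq-\frac{3B}{2\beta},\qquad h^2|B_{hh}|+h\beta|B_{h\beta}|+\beta^2|B_{\beta\beta}|\leq CB .
\]
Euler's identity, lemma \ref{grad} and $\kappa'\leq1/4$ give
\begin{align*}
(L+1)B&\leq\tfrac12B_\beta+CB\Big(\frac1h+\frac{|\nabla v|^2}{\beta^2}\Big)\\
&\leq\frac B\beta\Big(-\frac34+Ce^{2\kappa(\ell)-\ell}\Big)\leq\frac B\beta\Big(-\frac34+Ce^{-\ell/2}\Big).
\end{align*}
This is negative where $\ell$ exceeds a fixed constant. Elsewhere, $\beta$ is comparable to $h$ and $B/\beta\leq Ch^{-2}$. So $(L+1)B\leq Ch^{-2}$ everywhere. On $\{h\geq12\}$ we also have
\[
(L+1)h^{-2}\leq-h^{-2}+6h^{-3}\leq-\tfrac12h^{-2}.
\]
Hence, for a large $C_2$ independent of $\eps$, the function $\widetilde B=B+C_2h^{-2}$ satisfies $(L+1)\widetilde B<0$ on $\{h\geq12\}$.

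Since $(L+1)Q\geq0$, the quotient $Q/\widetilde B$ has no positive local maximum in $\{h>12\}$. It is at most $C$ on $\{h=12\}$, by lemma \ref{cpt}. Its upper limit at infinity is at most $C$, by \eqref{atinf} and because $q$ is decreasing. So $R\leq Q\leq C\widetilde B$ on $\{h\geq12\}$.

Finally, $\beta\geq1/2$ gives $B\leq4he^{-2\kappa(\log h)}$, and $\kappa'\leq1/4$ gives $h^{-2}\leq Che^{-2\kappa(\log h)}$. The region $\{h\leq12\}$ is covered by lemma \ref{cpt}.
\end{proof}

\subsection{Proof of theorem \ref{sharp}}

By lemma \ref{cpt}, $(g_\eps,f_\eps)$ converges smoothly on compact sets along a sequence $\eps\to0$. The limit $(g,f)$ is an EGS on $\mathbb{C}^2$. By the same lemma, it is complete and $f$ is proper. Lemmas \ref{grad} and \ref{scal} hold for the limit, with $v=y_1+1\leq h$. By \eqref{kappa}, $R\leq f\omega(f)$ outside a compact set.

We also have $R\leq o(h)$. So $|\nabla\rho|\geq1/2$ outside a compact set, and the level $\{\rho=t\}$ lies in $B(0,3t)$ for large $t$. This level is connected and meets both axes, because $f$ is strictly increasing along rays. Define
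\[
\Lambda=\int_0^{\ell}e^{-\kappa(s)}\,ds,\qquad\ell=\log(h/v).
\]
By lemma \ref{grad}, $|\nabla\ell|\leq Ce^{\kappa(\ell)}/\sqrt h$. Hence
\[
|\nabla\Lambda|\leq C/\rho .
\]
On the axis $\{z^2=0\}$ we have $v=h-1$, so $\ell\leq\log2$. On the axis $\{z^1=0\}$ we have $v=1$, so $\ell=\log h$. Since $\int_0^\infty e^{-\kappa}=\infty$, the range of $\Lambda$ on $\{\rho=t\}$ is an interval whose length tends to infinity with $t$.

A curve of length at most $t/2$ starting on this level stays in $\{\rho\geq t/2\}$, where $|\nabla\Lambda|\leq C/t$. So two points of the level at which the values of $\Lambda$ differ by at least $1$ are at distance at least $ct$. Therefore the ball of radius $3$ about $0$ in $(\mathbb{C}^2,t^{-2}g)$ contains a $c$-separated set whose cardinality tends to infinity with $t$. A Gromov--Hausdorff limit of compact balls is totally bounded, so no blow-down sequence converges. This proves the theorem for $n=4$.

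For $n>4$, take the product with the Gaussian soliton on $\mathbb{R}^{n-4}$. It is complete, has proper potential, and contains the same separated sets. Passing to the product leaves $R$ unchanged and increases $h$, and the function $h\mapsto he^{-2\kappa(\log h)}$ is increasing. So the bound of lemma \ref{scal} still holds, and \eqref{kappa} again gives $R\leq f\omega(f)$ at infinity. The last assertion of the theorem is the case $\omega(a)=(1+\log a)^{-2}$.\hfill$\square$

\end{document}
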